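\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[subsection]
\newtheorem{notation}[definition]{Notation}
\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{thm-intro}{Theorem}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Fp}{\overline{\mathbb{F}}_p}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\OK}{\mathcal{O}_K}
\newcommand{\ofr}{\mathfrak{o}}
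\newcommand{\afr}{\mathfrak{a}}
\newcommand{\bfr}{\mathfrak{b}}
\newcommand{\cfr}{\mathfrak{c}}
\newcommand{\dfr}{\mathfrak{d}}
\newcommand{\ffr}{\mathfrak{f}}
\newcommand{\mfr}{\mathfrak{m}}
\newcommand{\nfr}{\mathfrak{n}}
\newcommand{\pfr}{\mathfrak{p}}
\newcommand{\qfr}{\mathfrak{q}}
\newcommand{\Pfr}{\mathfrak{P}}
\newcommand{\Nm}{\mathbf{N}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Vc}{V_{\mathrm{cusp}}}
\newcommand{\Sord}{\mathbf{S}^{\mathrm{ord}}}
\newcommand{\bth}{\boldsymbol{\theta}}
\newcommand{\bla}{\boldsymbol{\lambda}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title[Petersson products with CM forms]{Kummer congruences for Petersson products and the conjecture of Hida--Tilouine on CM congruence modules}
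\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Petersson products of Hilbert cusp forms with CM theta series, divided by CM periods, are the values of a single integral functional on Katz's space of $p$-adic cusp forms. Combining this functional with Katz's Eisenstein measure, we determine the congruence module of the Hida family through any CM newform of level prime to $p$, for every unramified ordinary prime $p\geq 5$. It is cyclic and cut out by the anticyclotomic $p$-adic $L$-function, as conjectured by Hida and Tilouine. No hypothesis on the residual representation or the tame conductor is needed.
\end{abstract}

\maketitle

\begin{footnotesize}
\noindent 2020 \textit{Mathematics Subject Classification.} Primary 11F33, 11F41; Secondary 11F27, 11F67, 11R23.\\
\textit{Keywords:} Hilbert modular forms; congruence modules; $p$-adic measures; theta lifts.
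\end{footnotesize}

\tableofcontents

\section*{Introduction}

\subsubsection*{Katz's measure and congruences between cusp forms}

Let $K$ be a CM field with maximal real subfield $F$, and let $\Sigma$ be a $p$-ordinary CM type. Katz \cite{Ka78} obtained the $p$-adic $L$-function of $K$ by evaluating a measure of Hilbert Eisenstein series at CM points. Gamarra Segovia \cite{GS26} has recently recovered this measure from the Eisenstein--Kronecker classes of Kings--Sprang \cite{KS25}. These constructions explain why Hecke $L$-values, divided by CM periods, are integral. The present work concerns the arithmetic meaning of these integers.

A Hecke character $\psi$ of $K$ defines a Hilbert modular form $\theta_\psi$, which varies in a Hida family. The congruences between this family and all the others are measured by a congruence module, with characteristic power series $H(\psi)$. Hida and Tilouine \cite{HT93} conjectured that, up to a unit and local factors at the level,
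$$H(\psi)=\frac{h_K}{h_F}\cdot L_p^-(\psi),$$
where $L_p^-(\psi)$ is the anticyclotomic part of Katz's $p$-adic $L$-function for $\psi^-=\psi/\psi^c$.

\subsubsection*{Earlier work}

Hida and Tilouine used the Rankin--Selberg method to show that the right-hand side divides the left-hand side after inverting $p$. Hida \cite{Hi07} made this integral for conductors composed of split primes.

The opposite divisibility is of a different nature, since it bounds the congruences of $\theta_\psi$ with \emph{all} cusp forms. Hida \cite{Hi06} proved it through the integral basis problem and Taylor--Wiles systems. He assumes that $\psi^-$ has order prime to $p$ and split conductor, is non-trivial on each decomposition group above $p$, and is non-trivial over $K(\sqrt{(-1)^{(p-1)/2}p})$. The condition on the conductor was relaxed in \cite{Hi09}. The remaining hypotheses exclude Eisenstein primes and the characters with trivial zeros. For the latter, Betina--Dimitrov \cite{BD21} obtained partial results over $\Q$ and related the question to the four exponentials conjecture.

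\subsubsection*{Main results}

Assume that $p\geq5$ is unramified in $F$; we allow $F=\Q$. Let $W$ be a sufficiently large finite extension of $W(\Fp)$, and let $\Lambda$ be the Iwasawa algebra over $W$ of the anticyclotomic $\Z_p^{[F:\Q]}$-extension of $K$. Let $\psi$ be an algebraic Hecke character of conductor $\ffr$ prime to $p$, and put $\nfr=\dfr_{K/F}N_{K/F}(\ffr)$. We remove from $L_p^-(\psi)$ the Euler factors at $\nfr$, and set
\begin{equation}\label{eq:E}
E(\psi):=\prod_{\qfr\mid\nfr}\frac{\Nm\qfr-\eta(\qfr)}{\Nm\qfr-e_\qfr}.
\end{equation}
Here $\eta$ is the quadratic character of $K/F$, and $e_\qfr=1$ if some prime of $K$ above $\qfr$ does not divide $\ffr$, while $e_\qfr=0$ otherwise. If $\ffr$ is prime to $\bar\ffr$, then $E(\psi)L_p^-(\psi)$ is just the primitive anticyclotomic $p$-adic $L$-function.

\begin{thm-intro}[Theorem \ref{main}]\label{intro1}
The congruence module of the nearly ordinary family through $\theta_\psi$ is isomorphic to
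$$\Lambda\Big/\Big(\frac{h_K}{h_F}\,E(\psi)\,L_p^-(\psi)\Big).$$
The same formula holds after specialization to any classical member of the family whose weights are all at least $2$.
\end{thm-intro}

Thus the conjecture holds whether or not the residual representation is irreducible or $p$-distinguished, and it holds for the module itself rather than only for its characteristic ideal. We also identify Hida's canonical period of a CM form with a CM period $\Omega$.

\begin{thm-intro}[Corollary \ref{period}]\label{intro2}
Suppose that $\theta_\psi$ has weight $w+1$, with all $w_\sigma\geq4$. As $f$ runs through the $W$-integral cusp forms with the weight, level and central character of $\theta_\psi$, the numbers $\langle f,\theta_\psi\rangle/\Omega^{2w}$ generate the unit ideal of the valuation ring of $\C_p$.
\end{thm-intro}

Both results rest on the following counterpart of Katz's congruences. Here $\theta^\flat_{w,\varphi}$ is a binary theta series of weight $w+1$, modified by an Euler factor at $p$, and $(\,,)_\Gamma$ is the bilinear form of the Petersson product.

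\begin{thm-intro}[Theorem \ref{functional}]\label{intro3}
There is a tuple $\kappa$ of $p$-adic units with the following property. For every theta datum $\varphi$ of level $(\Gamma,\varepsilon)$, there is a $W$-valued linear functional $\lambda_\varphi$ on the integral $p$-adic cusp forms of level $(\Gamma,\varepsilon)$ such that
$$\lambda_\varphi(G)=\kappa^w\,\frac{(G,\theta^\flat_{w,\varphi})_\Gamma}{\Omega^{2w}}$$
for every $w\geq4$ and every classical cusp form $G$ of weight $w+1$.
\end{thm-intro}

The idea of the proof is as follows. If $G=h\theta'$ with $\theta'$ a theta series of weight one, a see-saw identity expresses the Petersson product as a CM value of the Shimizu lift \cite{Sh72} of $h$. This value is integral by the $q$-expansion principle. By the density of ordinary Hecke orbits, the series $\theta'$ generate the unit ideal in the ring of $p$-adic modular forms. Hence every integral cusp form is an integral sum of such products, provided that $h$ is allowed to be $p$-adic. This step replaces the basis problem, and it makes no reference to Galois representations.

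Dividing by a theta function in order to turn a Petersson product into a CM value is an idea of Viazovska \cite{Vi19}. Ehlen--Li--Schwagenscheidt \cite{ELS} used it to prove algebraicity over $\Q$. The splitting of a quaternary space into two norm forms is also central in \cite{Hi06}. Our proof that the functional is surjective follows the Rankin--Selberg argument of \cite{HT93,Hi07}.

We do not treat $p\leq3$, primes ramified in $F$, or families with no member of level prime to $p$. We make no claim about Selmer groups, whose comparison with the congruence module is a separate problem.

\subsubsection*{Overview}

The first section recalls $p$-adic Hilbert modular forms and proves that products with theta series generate all cusp forms. The second computes the theta lift and constructs $\lambda_\varphi$. The third compares this functional with Katz's measure and proves Theorems \ref{intro1} and \ref{intro2}.

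\section{Hilbert modular forms and theta series}

In the first two sections we work with the group $\SL_2$ and with levels prime to $p$.

\subsection{Notation}

\begin{notation}
Let $g=[F:\Q]$, let $\ofr$ and $\dfr$ be the ring of integers and the different of $F$, and let $\Nm$ be the absolute norm. Fix an isomorphism $\C\cong\C_p$. As $\Sigma$ is $p$-ordinary, each prime $\pfr\mid p$ of $F$ splits as $\Pfr\bar\Pfr$, where $\Pfr$ is the factor induced by $\Sigma$. We identify $\Sigma$ with the set of real embeddings of $F$ and use multi-index notation, so that $x^w=\prod_{\sigma\in\Sigma}\sigma(x)^{w_\sigma}$. An integer also denotes a constant tuple, and inequalities between tuples are componentwise. The ring $W\subset\C_p$ has uniformizer $\varpi$ and will be enlarged when necessary.

For $\tau=u+iv\in\Hc^g$ we put $\ee(\tau)=\exp(2\pi i\sum\tau_\sigma)$, $q^\xi=\ee(\xi\tau)$ and $d\mu=v^{-2}du\,dv$.
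\end{notation}

Let $\Gc=\SL_2(\ofr_{(p)})$. A \emph{level} is the intersection of $\Gc$ with a compact open subgroup of $\SL_2(\A_F^{p\infty})$. It is \emph{small} if it is neat, so in particular does not contain $-1$. Characters $\varepsilon\colon\Gamma\to W^\times$ are assumed to be trivial on some level.

In weight $k$ we put $(f|\gamma)(\tau)=(c\tau+d)^{-k}f(\gamma\tau)$. We write $S_k(\Gamma,\varepsilon)$ for the space of cusp forms with $f|\gamma=\varepsilon(\gamma)f$ whose Fourier coefficients $a_\xi(f)$ lie in $W[1/p]$. A form is \emph{integral} if they lie in $W$.

\subsection{\textit{p}-adic Hilbert modular forms}

Let $V(\Gamma)$ be Katz's ring of $p$-adic Hilbert modular forms of level $\Gamma$ over $W$, and $\Vc(\Gamma)$ its ideal of cusp forms. We use the following standard facts; see \cite[Chapter I]{Ka78}, \cite{Ch90}, \cite{Hi02} and \cite[Chapter 4]{Hi04}.

\begin{enumerate}[(V1)]
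\item The $q$-expansion map is injective on $V(\Gamma)/\varpi$. A classical form of level $\Gamma$ or $\Gamma\cap\Gamma_0(p)$ with coefficients in $W[1/p]$ defines an element of $V(\Gamma)[1/p]$ with the same $q$-expansion.
\item The group $\SL_2(\A_F^{p\infty})$ acts on $\bigcup_\Gamma V(\Gamma)$, extending the action of $\Gc$ on classical forms of level prime to $p$. The $\Gamma$-invariants are $V(\Gamma)$. The group $(\ofr\otimes\Z_p)^\times$ acts on $V(\Gamma)$, through $t\mapsto t^k$ in weight $k$.
\item If $\Gamma$ is small, the integral elements of $\bigoplus_{k\geq5}S_k(\Gamma)$ are dense in $\Vc(\Gamma)$.
\item If $\Gamma$ is small, the ordinary locus $X(\Gamma)$ of the minimal compactification over $\Fp$ is affine, and the sheaf of forms of parallel weight one on it is invertible. Moreover, $\Vc(\Gamma)/\varpi=\bigcup_mI_m$, where $I_m$ is the ideal of the cusps on the normalization $X_m$ of $X(\Gamma)$ in the $m$-th Igusa covering. The completion of $I_m$ at a cusp consists of the series $\sum_{\xi\gg0}a_\xi q^\xi$ which are invariant under its stabilizer.
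\end{enumerate}

\begin{notation}\label{CMpoint}
Choose $z_0\in K$ with $\Sigma(z_0)\in\Hc^g$, of valuation $0$ at every $\Pfr$ and $-1$ at every $\bar\Pfr$. The lattice $\dfr^{-1}+\ofr z_0$ agrees at $p$ with $\prod\bar\Pfr^{-1}$. It defines a CM abelian variety $\mathcal A$ with good ordinary reduction over $W$. The subgroup generated by $p^{-1}\dfr^{-1}$ is $\mathcal A[\prod\Pfr]$, which is the connected part of $\mathcal A[p]$.

Write an $\ofr\otimes W$-basis of the invariant differentials as $2\pi i\,\Omega\,dt$, where $t$ is the coordinate on $\C^\Sigma$. Up to $p$-adic units, $2\pi i\,\Omega$ is the CM period of Katz. The choice of an Igusa structure gives a tuple $\Omega_p$ of $p$-adic units and homomorphisms $\ev\colon V(\Gamma)\to W$ such that
\begin{equation}\label{eq:ev}
\ev(f)=(\Omega_p/\Omega)^kf(z_0)
\end{equation}
for every classical form $f$ of weight $k$ and level $\Gamma\cap\Gamma_0(p)$.
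\end{notation}

The next lemma allows us to shrink the level without losing powers of $p$.

\begin{lemma}\label{trace}
Let $\Gamma'$ be a small level which is normal in $\Gamma$ and contained in $\ker\varepsilon$. Then
$$\Tr_\varepsilon\colon\Vc(\Gamma')\to\Vc(\Gamma,\varepsilon),\qquad G\mapsto\sum_{\gamma\in\Gamma/\Gamma'}\varepsilon(\gamma)^{-1}G|\gamma$$
is surjective.
\end{lemma}

\begin{proof}
By completeness it suffices to show that $\Tr_\varepsilon$ maps each $I_m$ onto its $\varepsilon$-eigenspace. This can be checked on the completions at closed points $x\in X_m$, with $\Gamma/\Gamma'$ replaced by the stabilizer $D_x$.

If $x$ is not a cusp, the elements of $D_x$ come from roots of unity in a quadratic extension of $F$. Since $[F(\mu_p):F]=p-1>2$, the order of $D_x$ is prime to $p$.

If $x$ is a cusp, $D_x$ is induced by triangular matrices, acting by $q^\xi\mapsto\zeta q^{u^2\xi}$ with $u\in\ofr^\times$ and $\zeta$ a root of unity. The completion of $I_m$ is a product of lines, spanned by orbit sums of monomials, and $D_x$ permutes these lines. Since $\xi\neq0$, the stabilizer of a line is induced by unipotent matrices up to sign. Its order is prime to $p$ because the level is prime to $p$.

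In both cases the completion is a product of projective $\Fp[D_x]$-modules, and the assertion follows.
\end{proof}

\subsection{Binary theta series}

\begin{definition}
A \emph{theta datum} $\varphi$ is a finite family of $W$-valued Schwartz functions $\varphi_t$ on $\A_K^{p\infty}$, indexed by totally positive $t\in\ofr_{(p)}^\times$. It is \emph{basic} if only $t=1$ occurs. For $w\geq0$ put
$$\theta_{w,\varphi}:=\sum_t\sum_{x\in K}\varphi_t(x)\,\mathbf 1_{\OK\otimes\Z_p}(x)\,x^wq^{tx\bar x}.$$
We define $\theta^\flat_{w,\varphi}$ in the same way, replacing $\mathbf 1_{\OK\otimes\Z_p}$ by
$$\varphi_p^\flat:=\bigotimes_{\pfr\mid p}\big(\mathbf 1_{\mathcal O_{K,\pfr}}-\Nm\pfr^{-1}\mathbf 1_{\Pfr\bar\Pfr^{-1}\mathcal O_{K,\pfr}}\big).$$
\end{definition}

These are modular forms of weight $w+1$, of a level independent of $w$. The level is prime to $p$, since all the lattices used at $p$ are self-dual. For a cusp form $G$ and a form $\theta$ of weight $k$ we put
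$$(G,\theta)_\Gamma:=\int_{\Gamma\backslash\Hc^g}G(\tau)\,\theta(-\bar\tau)\,v^k\,d\mu.$$
We say that $\varphi$ \emph{has level} $(\Gamma,\varepsilon)$ if, for all $w$, the function $\theta^\flat_{w,\varphi}(-\bar\tau)v^{w+1}$ transforms under $\Gamma$ with weight $-w-1$ and character $\varepsilon^{-1}$.

If $\varphi$ is basic and $\gamma\in\Gc$, then $\theta_{0,\varphi}|\gamma=\theta_{0,\varphi'}$ for another basic datum $\varphi'$. Indeed, the formulas for the Weil representation away from $p$ only involve roots of unity and constants prime to $p$.

\begin{lemma}\label{unit}
There are basic data $\varphi_1,\dots,\varphi_r$, a level $\Gamma$ and elements $b_i\in V(\Gamma)$ such that $\sum_ib_i\theta_{0,\varphi_i}=1$.
\end{lemma}

\begin{proof}
Let $\vartheta=\sum_{x\in\OK}q^{x\bar x}$, and let $Z\subset\varprojlim_\Gamma X(\Gamma)$ be the common zero locus of the translates of $\vartheta$. Its image at a small level of $\vartheta$ is closed and stable under prime-to-$p$ Hecke correspondences. It does not contain the cusp $\infty$, where $\vartheta$ takes the value $1$. The Hecke correspondences act transitively on cusps, and the Hecke orbit of every other point of $X(\Gamma)$ is Zariski dense by Chai's theorem \cite[\S5]{Ch95}. Hence $Z$ is empty.

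By quasi-compactness, finitely many translates $\theta_{0,\varphi_i}$ have no common zero on some $X(\Gamma)$. They then generate the sheaf of weight one on the affine formal scheme lifting $X(\Gamma)$. This gives sections $b_i$ of weight $-1$ as required.
\end{proof}

We also need a classical version of this statement, in which denominators are allowed.

\begin{lemma}\label{span}
If $k\geq5$, every element of $S_k(\Gamma)$ is a finite sum of products $h\theta_{0,\varphi'}$, where $\varphi'$ is basic and $h\in S_{k-1}(\Gamma')$ for some level $\Gamma'$.
\end{lemma}

\begin{proof}
We may extend scalars to $\C$. The span of the products is stable under $\Gc$. By averaging, it suffices to show that a form $f\in S_k(\Gamma)$ orthogonal to all of them is zero.

For an integer $M$ prime to $p$, take the theta series $\vartheta(M^2\tau)$. Take for $h$ a Poincar\'e series of weight $k-1$ and exponent $\xi\gg0$. Unfolding gives
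$$\int_{(\R^g/\mathfrak l)\times\R_{>0}^g}f(\tau)\,\overline{q^\xi\,\vartheta(M^2\tau)}\,v^k\,d\mu=0,$$
where $\mathfrak l$ is a lattice of periods of the integrand, independent of $M$. We have $f\ll v^{-k/2}$ and $|\vartheta(M^2\tau)|\leq\vartheta(iv)\ll\prod(1+v_\sigma^{-1})$. Since $k\geq5$, dominated convergence applies as $M\to\infty$. As $\vartheta(M^2\tau)\to1$, we obtain $a_\xi(f)=0$.
\end{proof}

\section{Construction of the \textit{p}-adic Petersson functional}

We now express Petersson products as CM values of a theta lift. The computation of the lift is classical in nature. We give it in full because the argument depends on the exact constants.

\subsection{The theta lift}

Let $z,z'\in\Hc^g$ have imaginary parts $y,y'$. For $X=\sm abcd\in M_2(F)$ put $L_X(z,z'):=czz'+az+dz'+b$. At each real place we have
\begin{equation}\label{eq:det}
|L_X(z,z')|^2-|L_X(z,\bar z')|^2=4yy'\det X.
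\end{equation}

\begin{definition}
For $w\geq1$, and writing $L=L_X(z,z')$, put
$$k(X):=v^{w+1}\Big(\frac{2i\bar L}{4yy'}\Big)^w\ee(-\tau\det X)\exp\Big(-\pi\sum_\sigma\frac{v_\sigma|L_\sigma|^2}{y_\sigma y'_\sigma}\Big).$$
For a Schwartz function $\Phi$ on $M_2(\A_F^\infty)$ and a cusp form $h$ of weight $w$, the \emph{theta lift} of $h$ is
$$\Theta_\Phi(h)(z,z'):=\int_{\Gamma\backslash\Hc^g}h(\tau)\sum_{X\in M_2(F)}\Phi(X)k(X)\,d\mu.$$
Here $\Gamma$ is a sufficiently small congruence subgroup. The invariance of the integrand will follow from the computation below.
\end{definition}

For $M=\sm{a'}{b'}cd$ let $\hat k(M)=\int k\sm abcd\ee(ab'-ba')\,da\,db$. Let $\hat\Phi$ be the corresponding partial Fourier transform on the finite adeles, for the self-dual measure. Poisson summation gives $\sum\Phi(X)k(X)=\sum\hat\Phi(M)\hat k(M)$.

\begin{lemma}\label{fourier}
Put $A=\tau(cz+d)-(a'z+b')$ and $A'=\tau(c\bar z+d)-(a'\bar z+b')$. The factor of $\hat k(M)$ at a real place is
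$$y'\Big(\frac{A'}{2iy}\Big)^w\exp\Big(2\pi iz'\det M-\frac{\pi y'|A|^2}{yv}\Big).$$
\end{lemma}

\begin{proof}
Put $Y=cz+d$ and $Z=-(a'z+b')$, so that $A=\tau Y+Z$ and $A'=\tau\bar Y+\bar Z$. We take $L=az+b+Yz'$ as the variable, so $da\,db=d^2L/y$. The oscillating factor $\ee(ab'-ba'-\tau\det X)$ becomes
$$\exp\Big(\frac\pi y(\bar LA-LA')+\frac\pi y(Yz'A'-\bar Y\bar z'A)\Big).$$
Now use
$$\int_\C\bar L^we^{-t|L|^2+rL+s\bar L}\,d^2L=\frac\pi t\Big(\frac rt\Big)^we^{rs/t}$$
with $t=\pi v/yy'$, $r=-\pi A'/y$ and $s=\pi A/y$. The result is $y'(A'/2iy)^we^Q$, where
$$Q=-\frac{\pi y'AA'}{yv}+\frac\pi y(Yz'A'-\bar Y\bar z'A).$$
With $m=\det M$, write $Z\bar Y=R-imy$ with $R$ real. Expanding gives
$$Q=2\pi im\operatorname{Re}z'-\frac{\pi y'}{yv}\big(|\tau|^2|Y|^2+2uR+|Z|^2\big).$$
The bracket equals $|A|^2+2mvy$, which proves the formula.
\end{proof}

In particular, replacing $(M,\tau)$ by $(\gamma M,\gamma\tau)$ multiplies $\hat k$ by the automorphy factor of weight $-w$. We may therefore take for $\Gamma$ any small group which fixes $h$ and under which $\hat\Phi$ is left invariant.

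\begin{proposition}\label{expansion}
We have
$$\Theta_\Phi(h)(z,z')=\sum_{\substack{M\in\Gamma\backslash M_2(F)\\\det M\gg0}}\hat\Phi(M)\,(\det M)^{w-1}(cz+d)^{-w}\,h(Mz)\,\ee(z'\det M).$$
This is a holomorphic cusp form of weight $w$ in each variable, of a level depending only on $\Phi$.
\end{proposition}

\begin{proof}
The sum $\sum|\hat\Phi\hat k|$ has moderate growth and $h$ is cuspidal, so we may unfold orbit by orbit. The matrix $M=0$ contributes nothing, as $w\geq1$. A matrix of rank one is $\SL_2(F)$-equivalent to one with $c=d=0$. For such a matrix $\hat k$ does not depend on $u$ and the stabilizer is unipotent. Its contribution thus involves a constant term of $h$, and vanishes.

An invertible $M$ has trivial stabilizer, and we integrate over $\Hc^g$ one variable at a time. Put $\zeta=Mz$, so that $A=Y(\tau-\zeta)$ and $A'=\bar Y(\tau-\bar\zeta)$.

If $m<0$, the exponential depends only on the hyperbolic distance from $\tau$ to $\bar\zeta\in\Hc$, because $|A|^2=|A'|^2-4mvy$. The holomorphic function $h(\tau)(\tau-\bar\zeta)^w$ vanishes at $\bar\zeta$, so the integral is zero by the mean value property.

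If $m>0$, put $s=|\tau-\zeta|^2/(4v\operatorname{Im}\zeta)$. The disc about $\zeta$ through $\tau$ has area $4\pi s$, and $\pi y'|A|^2/yv=4\pi my's$. By the mean value property the integral equals
$$y'\Big(\frac{\bar Y\operatorname{Im}\zeta}{y}\Big)^wh(\zeta)\,\ee(mz')\int_0^\infty e^{-4\pi my's}\,4\pi\,ds=m^{w-1}Y^{-w}h(\zeta)\,\ee(mz').$$
This proves the formula.

Finally, $L_X(z,z')=(z',1)\sm cdab(z,1)^t$. Hence the action in weight $w$ of a pair $(\gamma,\gamma')\in\SL_2(F)^2$ on $\Theta_\Phi(h)$ amounts to transporting $\Phi$ by the substitution $\sm cdab\mapsto\gamma'^t\sm cdab\gamma$. This gives modularity. The formula, applied to all translates of $\Phi$, gives cuspidality.
\end{proof}

\subsection{The value at a CM point}

With $z_0$ as in Notation \ref{CMpoint}, put $\Delta=z_0-\bar z_0$ and $\nu=\Delta\bar z_0/z_0$. Then $\nu$ has valuation $-2$ at each $\Pfr$, and $\bar\nu$ has valuation $0$. In particular,
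$$\kappa:=2i\,\Omega_p^2/\bar\nu$$
is a tuple of $p$-adic units.

\begin{proposition}\label{product}
Let $\varphi,\varphi'$ be basic data. For every sufficiently small level $\Gamma$ there is a $W$-linear map $\mu_{\varphi'}\colon\Vc(\Gamma)\to W$ such that
$$\mu_{\varphi'}(h)=\kappa^w\,\Omega^{-2w}\,(h\theta_{0,\varphi'},\theta^\flat_{w,\varphi})_\Gamma$$
for all $w\geq1$ and $h\in S_w(\Gamma)$.
\end{proposition}

\begin{proof}
Identify $M_2(F)$ with $K^2$ by
$$x_1=\overline{L_X(z_0,z_0)}/\nu,\qquad x_2=L_X(z_0,\bar z_0)/\Delta.$$
By \eqref{eq:det} we have $\det X=x_1\bar x_1-x_2\bar x_2$. Let $\Phi(X)=(\varphi\otimes\varphi_p^\flat)(x_1)\cdot(\varphi'\otimes\mathbf 1_{\OK\otimes\Z_p})(x_2)$, and let $\Gamma$ fix $\hat\Phi$. At $z=z'=z_0$ the kernel is
$$k(X)=(2i/\bar\nu)^w\,v^{w+1}x_1^w\,\ee(-x_1\bar x_1\bar\tau)\,\ee(x_2\bar x_2\tau).$$
Consequently,
\begin{equation}\label{eq:seesaw}
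\Theta_\Phi(h)(z_0,z_0)=(2i/\bar\nu)^w\,(h\theta_{0,\varphi'},\theta^\flat_{w,\varphi})_\Gamma.
\end{equation}

We next compute $\Phi$ at $\pfr\mid p$. Let $r$ and $s^{-1}$ be the images of $z_0$ and $\bar z_0$ in $K_\Pfr=F_\pfr$, so that $r$ is a unit and $s$ is a uniformizer. Up to units, the components at $(\Pfr,\bar\Pfr)$ are
\begin{align*}
x_1&=\big(c+(a+d)s+bs^2,\ \ b+(a+d)r+cr^2\big),\\
x_2&=\big(cr+d+(ar+b)s,\ \ cr+a+(dr+b)s\big).
\end{align*}
As $(r,1)$ and $(1,s)$ form a basis of $\ofr_\pfr^2$, the lattice $M_2(\ofr_\pfr)$ corresponds to $\mathcal O_{K,\pfr}^2$. The lattice $\mathcal M=\sm{\ofr_\pfr}{\pfr^{-1}}{\pfr}{\ofr_\pfr}$ maps into $\Pfr\bar\Pfr^{-1}\mathcal O_{K,\pfr}\oplus\mathcal O_{K,\pfr}$, and hence onto it, by comparing volumes. Thus
$$\Phi_\pfr=\mathbf 1_{M_2(\ofr_\pfr)}-\Nm\pfr^{-1}\mathbf 1_{\mathcal M}.$$
This has two consequences. First, $\Theta_\Phi(h)$ has level $\Gamma''\cap\Gamma_0(p)$ in both variables, for a fixed level $\Gamma''$. Second, $\hat\Phi_\pfr$ is the characteristic function of the matrices in $M_2(\ofr_\pfr)$ with unimodular first column. In particular, $\hat\Phi$ is $W$-valued and $\Gamma$ can indeed be taken prime to $p$.

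The $\Gc$-orbits of such matrices with determinant $n$ are represented by $\sm1b0n$, with $b\in\ofr_{(p)}/n\ofr_{(p)}$. Choose the representatives $b$ sufficiently close to $0$ in $\A_F^{p\infty}$, and put
$$h_n:=\sum_{\gamma\in\Gamma\backslash\Gc}\hat\Phi\big(\gamma\sm100n\big)\,h|\gamma,$$
which is a finite sum. By Proposition \ref{expansion}, the coefficient of $\ee(nz')$ in $\Theta_\Phi(h)$ is $\Nm(n)^{-1}\sum_bh_n((z+b)/n)$. Summing over $b$ gives
\begin{equation}\label{eq:qexp}
\Theta_\Phi(h)=\sum_{\substack{m,n\in\ofr_{(p)}\\m,n\gg0}}\frac{\#(\ofr_{(p)}/n\ofr_{(p)})}{\Nm(n)}\,a_{mn}(h_n)\,\ee(mz+nz').
\end{equation}
The fraction is a $p$-adic unit, and the weight $w$ does not appear in this formula.

Now let $h=\sum_wh^{(w)}$ be an integral element of $\bigoplus_{w\geq1}S_w(\Gamma)$, and put $\Theta_\Phi(h)=\sum_w\Theta_\Phi(h^{(w)})$. By (V1) and (V2), each $h_n$ is integral. Therefore $\Theta_\Phi(h)$ is an element of $(V(\Gamma'')\otimes V(\Gamma''))[1/p]$ with integral $q$-expansion. Write it as $\sum f_i\otimes f_i'$, with $f_i\in V(\Gamma'')$ linearly independent modulo $\varpi$. By (V1), the $f_i'$ are then integral too. Hence
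$$\mu_{\varphi'}(h):=(\ev\otimes\ev)\,\Theta_\Phi(h)\in W.$$
This map extends to $\Vc(\Gamma)$ by (V3). It has the required values by \eqref{eq:ev} and \eqref{eq:seesaw}.
\end{proof}

\subsection{The functional}

\begin{theorem}\label{functional}
Let $\varphi$ be a theta datum of level $(\Gamma,\varepsilon)$. There is a unique $W$-linear map $\lambda_\varphi\colon\Vc(\Gamma,\varepsilon)\to W$ such that
$$\lambda_\varphi(G)=\kappa^w\,\Omega^{-2w}\,(G,\theta^\flat_{w,\varphi})_\Gamma$$
for all $w\geq4$ and $G\in S_{w+1}(\Gamma,\varepsilon)$.
\end{theorem}

\begin{proof}
Uniqueness follows from (V3) and Lemma \ref{trace}.

Suppose first that $\varphi$ is basic. Choose $\varphi_i$ and $b_i$ as in Lemma \ref{unit}. Let $\Gamma'$ be a level which fixes the $b_i$ and is small enough for Proposition \ref{product} to apply to each $\varphi_i$. Define
$$\lambda'\colon\Vc(\Gamma')\to W,\qquad\lambda'(G):=\sum_i\mu_{\varphi_i}(b_iG).$$
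At deeper levels we divide all integrals by the index in $\Gamma'$. With this normalization, $\lambda'$ and every $\mu_{\varphi'}$ are defined on $p$-adic cusp forms of all levels, and are bounded at each level.

For any basic datum $\varphi'$ and any $p$-adic cusp form $f$ we have
$$\mu_{\varphi_i}(f\theta_{0,\varphi'})=\mu_{\varphi'}(f\theta_{0,\varphi_i}).$$
Indeed, for classical $f$ both sides compute the Petersson product of $f\theta_{0,\varphi'}\theta_{0,\varphi_i}$, and the general case follows by (V3). Applying this to $f=b_ih$ gives
$$\lambda'(h\theta_{0,\varphi'})=\sum_i\mu_{\varphi'}(hb_i\theta_{0,\varphi_i})=\mu_{\varphi'}(h).$$
By Lemma \ref{span}, $\lambda'$ therefore satisfies the interpolation formula at level $\Gamma'$.

For a datum indexed by $t\neq1$, the change of variables $\tau\mapsto t^{-1}\tau$ reduces us to the basic case at a conjugate level. It replaces $G$ by $t^{-w-1}G(t^{-1}\tau)$, and this operation preserves integral sums of forms by (V1) and (V2). By linearity, $\lambda'$ exists for every datum once $\Gamma'$ is small enough.

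Finally, take $\Gamma'$ normal in $\Gamma$ and contained in $\ker\varepsilon$. Let $\lambda_\varphi$ be the restriction of $\lambda'$, divided by the degree of $\Gamma'\backslash\Hc^g\to\Gamma\backslash\Hc^g$. It has the required values. We have $\lambda'(G'|\gamma)=\varepsilon(\gamma)\lambda'(G')$ for $\gamma\in\Gamma$, first for classical $G'$ and then in general. Hence
$$\lambda_\varphi(\Tr_\varepsilon G')=\#(\Gamma\cap\{\pm1\})\cdot\lambda'(G')\in W$$
for all $G'\in\Vc(\Gamma')$. By Lemma \ref{trace}, $\lambda_\varphi$ is $W$-valued.
\end{proof}

\section{Congruence modules and comparison with Katz's measure}

We now pass to $\GL_2$. Theorem \ref{functional} gives an integral functional on Hida families. We compute its value on the CM family and use the Eisenstein measure to show that it is surjective.

\subsection{CM families}

\begin{notation}
A Hecke character $\psi$ has \emph{type} $(a,b)$ if $\psi(x\OK)=\psi_f(x)x^a\bar x^b$, with $\psi_f$ a character modulo the conductor. Then $a+b$ is a constant tuple $n$, and we put $w=a-b$. We write $\psi^c(\afr)=\psi(\bar\afr)$ and $\psi^*(\afr)=\overline{\psi(\bar\afr)}$. The character $\psi^*$ has the same type as $\psi$.

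Let $Z^-\cong\Z_p^g$ be the anticyclotomic Galois group, $Z$ its product with the cyclotomic one, and $\Lambda=W[[Z^-]]$. For every sufficiently divisible type there is a Hecke character of conductor $1$ whose $p$-adic avatar factors through $Z$. We fix a lattice $\LL\cong\Z^{g+1}$ of such characters, and let $\LL^-$ be its anticyclotomic part. They are Zariski dense in the spectra of $W[[Z]]$ and $\Lambda$, respectively. For $u\in(\ofr\otimes\Z_p)^\times$ and $\afr$ prime to $p$, the functions $u^a$, $u^b$ and $\rho(\afr)$ of a character $\rho\in\LL$ of type $(a,b)$ are given by elements of $Z$.
\end{notation}

Fix $\psi$ and $\nfr$ as in the introduction. Let $\cfr$ run through representatives, prime to $p\nfr$, of the narrow class group modulo squares. A cusp form $f$ on $\GL_2$ with the weight, level and central character of $\theta_\psi$ is determined by its components
$$f_\cfr=\sum_{\xi\gg0}\xi^{-b}C(\xi\cfr,f)\,q^\xi\in S_{w+1}(\Gamma_\cfr,\varepsilon),\qquad\Gamma_\cfr=\SL_2(F)\cap\begin{pmatrix}\ofr&\cfr\dfr^{-1}\\\nfr\cfr^{-1}\dfr&\ofr\end{pmatrix}.$$
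Here $C(\mfr,\theta_\psi)=\sum_{N_{K/F}\afr=\mfr}\psi(\afr)$, and $\varepsilon$ is the nebentypus. The form $f$ is integral if its components are. The Petersson product is
$$\langle f,f'\rangle:=\sum_\cfr\Nm\cfr^{-n-1}\int_{\Gamma_\cfr\backslash\Hc^g}f_\cfr\,\overline{f'_\cfr}\,v^{w+1}d\mu.$$
In particular, $\langle f,\theta_\psi\rangle=\sum_\cfr\Nm\cfr^{-n-1}(f_\cfr,\theta_{\psi^*,\cfr})_{\Gamma_\cfr}$.

Let $(\bfr,t)$ run through representatives, prime to $p\nfr$, of the finitely many $K^\times$-orbits of pairs with $N_{K/F}\bfr=t\cfr$ and $t\gg0$. Then
\begin{equation}\label{eq:theta}
\theta_{\psi,\cfr}=\frac1{\#\mu(K)}\sum_{(\bfr,t)}t^{-b}\psi(\bfr)\sum_{x\in\bfr^{-1}}\psi_f(x)\,x^wq^{tx\bar x},
\end{equation}
and $\#\mu(K)$ is prime to $p$. By Hecke's transformation formula, each inner sum has level $\Gamma_\cfr$ and nebentypus $\varepsilon$, whatever the exponent $w$.

We now replace $\psi$ by $\psi\rho$ with $\rho\in\LL^-$. This does not change $\nfr$, $\varepsilon$, $n$ or the central character, and $(\psi\rho)^*=\psi^*\rho$. From now on $a$, $b$ and $w$ refer to $\psi\rho$. Keeping in \eqref{eq:theta} only the $x$ which are units at all $\Pfr$ gives a series $\bth$ with coefficients in $\Lambda$. This is the \emph{CM family} through $\theta_\psi$. Its specializations satisfy $\bth_\rho\equiv\theta_{\psi\rho}\pmod{p^{\min w}}$ when $w\geq1$.

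Let $e=\lim U_p^{m!}$, and let $\Sord\subset\bigoplus_\cfr\Vc(\Gamma_\cfr,\varepsilon)\hat\otimes\Lambda$ be the module of nearly ordinary $\Lambda$-adic cusp forms with the weight and central character of $\bth$. We use the following results of Hida (\cite{Hi02}, \cite[Chapter 4]{Hi04}), which descend from neat level by Lemma \ref{trace}.

\begin{enumerate}[(H1)]
\item The $\Lambda$-module $\Sord$ is finitely generated. At any character $\rho$ of $Z^-$ such that $\psi\rho$ is algebraic with $w\geq1$, it specializes onto the integral classical nearly ordinary forms of the corresponding weight, level and character.
\item If $\rho\in\LL^-$ and $w\geq4$, each of these forms is congruent modulo $p^{\min w}$ to an integral classical form of level $\nfr$. Indeed, it is old at $p$, and $T_p\equiv U_p\pmod{p^{\min w}}$.
\end{enumerate}

Since $\theta_{\psi\rho}$ is new at $\nfr$, its eigenvalues for the operators $T(\qfr)$ with $\qfr\nmid p\nfr$ occur exactly once in the spaces of (H1). The same therefore holds for $\bth$ over the fraction field of $\Lambda$.

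\begin{definition}
Let $\mathbf S^\perp\subset\Sord$ consist of the forms lying in the sum of the other generalized eigenspaces. The \emph{congruence module} of $\bth$ is $\Sord/(\Lambda\bth\oplus\mathbf S^\perp)$. The congruence module of a classical specialization is defined in the same way.
\end{definition}

By the duality between cusp forms and Hecke operators, the characteristic power series of this module is the series $H(\psi)$ of the introduction.

Formula \eqref{eq:theta} writes $\theta_{\psi^*\rho,\cfr}$ as a $\Lambda$-linear combination of theta series whose data do not depend on $\rho$. Take the same combination of the functionals of Theorem \ref{functional}, multiply by $\Nm\cfr^{-n-1}$ and sum over $\cfr$. We obtain a $\Lambda$-linear map
$$\bla\colon\bigoplus_\cfr\Vc(\Gamma_\cfr,\varepsilon)\hat\otimes\Lambda\to\Lambda.$$
Multiplying all ideals by $\Pfr\bar\Pfr^{-1}$ multiplies $\theta_{\psi^*\rho}$ by $(\psi^*\rho)^-(\Pfr)$. Thus, for $\rho\in\LL^-$ with $w\geq4$ and classical $f$ of level $\nfr$,
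\begin{equation}\label{eq:interp}
\bla_\rho(f)=\kappa^w\prod_{\pfr\mid p}\Big(1-\frac{(\psi^*\rho)^-(\Pfr)}{\Nm\pfr}\Big)\cdot\frac{\langle f,\theta_{\psi\rho}\rangle}{\Omega^{2w}}.
\end{equation}
The product over $\pfr$ is congruent to $1$ modulo $p^{\min w-1}$.

\subsection{Special values}

We will compare Iwasawa functions at points of large weight, where the Euler factors at $p$ tend to $1$. A function on a lattice of characters is \emph{admissible} if it is a $p$-adic unit times a homomorphism into the $p$-adic units. We write $\doteq$ for equality up to an admissible factor.

\begin{lemma}\label{compare}
Let $R=W[[\Z_p^r]]$, and let $\mathbb M$ be a Zariski dense lattice of $W$-valued characters of $\Z_p^r$. Let $m$ be the minimum of finitely many affine functions on $\mathbb M$ whose linear parts are all positive at some point. Let $A\in R$ and $0\neq B\in R[1/p]$. Suppose that
$$A(P)\equiv c(P)B(P)\pmod{p^{m(P)-C}}$$
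whenever $m(P)$ is large, with $c$ admissible and $C$ a constant. Then $A(P)=c(P)B(P)$ for all $P\in\mathbb M$, and $A/B\in R^\times$.
\end{lemma}

\begin{proof}
Choose $P_0$ at which all the linear parts are positive. After replacing it by a power, we may assume that $c(P_0)/c(1)$ is a principal unit. Passing to the limit along $PP_0^{p^i}$ gives the first assertion. In particular, $c$ takes values in $W^\times$.

Write $A/(c(1)B)=A_1/B_1$ with $A_1,B_1\in R$ coprime. By density, the identity
$$A_1(PQ)B_1(P)B_1(Q)=B_1(PQ)A_1(P)A_1(Q)$$
holds in the factorial ring $R\hat\otimes R$. The elements $A_1(P)A_1(Q)$ and $B_1(P)B_1(Q)$ are coprime, so $A_1(P)A_1(Q)$ divides $A_1(PQ)$. Setting $Q=1$ shows that $A_1(1)$ is a unit, and hence so is $A_1$. The same argument applies to $B_1$.
\end{proof}

From now on, all Hecke $L$-functions are taken without their Euler factors at $\nfr$. For $\chi$ of conductor prime to $p$ and type $(j,-l-j)$, with $j\geq0$ and $l\geq1$ an integer, put
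$$L^{\mathrm{alg}}(\chi):=\frac{\Gamma(l+j)}{\pi^{l+j}}\cdot\frac{L(0,\chi)}{\Omega^{l+2j}}.$$

\begin{theorem}[{\cite{Ka78}, \cite{HT93}, \cite{BH13}}]\label{katz}
Let $\chi_0$ be an algebraic Hecke character of conductor prime to $p$. There is an element $\rho\mapsto L_p(\chi_0\rho)$ of $W[[Z]]$ such that
$$L_p(\chi)\doteq\prod_{\pfr\mid p}\big(1-\chi(\Pfr)\big)\big(1-\chi(\bar\Pfr)^{-1}\Nm\pfr^{-1}\big)\cdot L^{\mathrm{alg}}(\chi)$$
for all $\chi\in\chi_0\LL$ of the above type. This element is not divisible by $\varpi$.
\end{theorem}

The first statement is due to Katz and, for general conductors, to Hida--Tilouine. The second is the theorem of Burungale--Hsieh, which extends results of Gillard and Hida. Removing Euler factors at $\nfr$ does not affect it, since Frobenius elements have infinite order in $Z$. The Euler factor at $p$ is congruent to $1$ modulo $p^{\min j}$.

We define $L_p^-(\psi)\in\Lambda$ as the function $\rho\mapsto L_p((\psi\rho)^-\Nm^{-1})$. This corresponds to $l=2$ and $j=w-1$. It is non-zero, because $L(1,(\psi\rho)^-)\neq0$.

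\subsubsection{Two Rankin--Selberg integrals}

Let $\rho\in\LL^-$, and let $\rho'\in\LL$ have type $(a',b')$. Put
$$w'=a'-b',\qquad j=a+b',\qquad l=-(a+b+a'+b'),$$
so that $w=w'+l+2j$. Assume that $w',j\geq1$ and $l\geq3$. Let $\theta'$ be the theta series of $\rho'$, with the sum restricted to ideals prime to $\nfr$. Its level divides a fixed power $\nfr'$ of $\nfr$.

Let $\omega$ be the restriction of $\psi^*\rho\rho'$ to the ideals of $F$ prime to $\nfr$, and write $\omega(d\ofr)=\omega_f(d)d^{-l}$. Consider the Eisenstein series of parallel weight $l$,
$$E_\cfr(\tau):=\frac{\Gamma(l)}{(-2\pi i)^l}\sum_{[\afr]\in\mathrm{Cl}_F}\omega(\afr)^{-1}\sideset{}{'}\sum_{(c,d)\in(\afr\nfr'\cfr^{-1}\dfr\times\afr)/\ofr^\times}\frac{\omega_f(d)}{(c\tau+d)^l},$$
where $\omega_f(d)=0$ unless $d$ is prime to $\nfr$. Let $\delta^j$ be the Maass--Shimura operator, and $\mathrm d^j\colon q^\xi\mapsto\xi^jq^\xi$ its $p$-adic counterpart. The functions $\Nm\cfr^n\,\theta'_\cfr\,\delta^jE_\cfr$ are the components of a nearly holomorphic cusp form $G$ of level $\nfr'$, with the weight and central character of $\theta_{\psi\rho}$.

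\begin{proposition}\label{RS}
With the Petersson products taken at levels $\nfr'$ and $\nfr$ respectively,
\begin{align}
\Omega^{-2w}\langle G,\theta_{\psi\rho}\rangle&\doteq L^{\mathrm{alg}}(\psi^*\rho\rho')\,L^{\mathrm{alg}}(\psi^*\rho\rho'^c),\label{eq:RS1}\\
\Omega^{-2w}\langle\theta_{\psi\rho},\theta_{\psi\rho}\rangle&\doteq\frac{h_K}{h_F}\,E(\psi)\,L^{\mathrm{alg}}\big((\psi\rho)^-\Nm^{-1}\big).\label{eq:RS2}
\end{align}
\end{proposition}

\begin{proof}
These are the usual integrals of \cite[\S4]{Sh78} and \cite[\S7]{HT93}; we check the constants. Up to a fixed power of $2$, our Petersson product is the integral over $\PGL_2(F)\backslash\PGL_2(\A_F)$ for the measure giving the level subgroup volume $1$. With this measure, unfolding introduces only powers of $2$ and of the discriminant of $F$.

In \eqref{eq:RS1}, the section defining $\delta^jE$ contributes $\Gamma(l+j)(-2\pi i)^{-l}(-4\pi v)^{-j}L(0,\omega)$. The integral over $v$ contributes $\Gamma(w-j)(4\pi)^{j-w}$. The finite places give
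$$L(0,\omega)\sum_{(\mfr,\nfr)=1}C(\mfr,\theta_{\psi^*\rho})\,C(\mfr,\theta')=L(0,\psi^*\rho\rho')\,L(0,\psi^*\rho\rho'^c).$$
The two characters have parameters $(l,w'+j)$ and $(l,j)$. Since $l+w'+j=w-j$, the Gamma factors and the powers of $\pi$ and $\Omega$ agree with those in \eqref{eq:RS1}.

For \eqref{eq:RS2}, the Rankin--Selberg series of $\theta_{\psi\rho}$ with its conjugate, in the unitary normalization, is
$$\frac{\zeta_F(s)\,L(s,\eta)\,L(s,(\psi\rho)^-)}{\zeta_F(2s)}\prod_{\qfr\mid\nfr}(1-e_\qfr\Nm\qfr^{-s})^{-1}.$$
The Eisenstein series of weight zero and level $\nfr$ has residue $\pi^g\operatorname{Res}_{s=1}\zeta_F(s)/\zeta_F(2)$ up to a $p$-adic unit, again with the Euler factors at $\nfr$ removed. Taking residues gives
$$\langle\theta_{\psi\rho},\theta_{\psi\rho}\rangle\doteq\frac{\Gamma(w+1)}{\pi^{w+1}}L(1,(\psi\rho)^-)\cdot\frac{L(1,\eta)}{\pi^g}\prod_{\qfr\mid\nfr}(1-e_\qfr\Nm\qfr^{-1})^{-1},$$
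where $\pi^g$ is an ordinary power. By the class number formula, the factor after the dot is $(h_K/h_F)E(\psi)$ times a $p$-adic unit.
\end{proof}

\subsection{The congruence module}

\begin{theorem}\label{main}
The map $\bla\colon\Sord\to\Lambda$ is surjective with kernel $\mathbf S^\perp$, and $\Lc:=\bla(\bth)$ is a unit multiple of $(h_K/h_F)E(\psi)L_p^-(\psi)$. Consequently,
$$\Sord/(\Lambda\bth\oplus\mathbf S^\perp)\cong\Lambda/(\Lc).$$
For every $W$-valued character $\rho$ as in \textnormal{(H1)}, the congruence module of $\bth_\rho$ is $W/(\Lc(\rho))$.
\end{theorem}

\begin{proof}
We first compute $\Lc$. Since $\bla_\rho$ is integral, $\Lc(\rho)\equiv\bla_\rho(\theta_{\psi\rho})\pmod{p^{\min w}}$. By \eqref{eq:interp}, \eqref{eq:RS2} and Theorem \ref{katz}, Lemma \ref{compare} applies with $A=\Lc$, $B=(h_K/h_F)E(\psi)L_p^-(\psi)$ and $m=\min w$. This proves the assertion about $\Lc$. It also shows that, for $\rho\in\LL^-$ with $w\geq4$,
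\begin{equation}\label{eq:L}
\Lc(\rho)\doteq u_\rho\,\Omega^{-2w}\langle\theta_{\psi\rho},\theta_{\psi\rho}\rangle,\qquad u_\rho\equiv1\pmod{p^{\min w-1}}.
\end{equation}

Next we determine the kernel. Let $\mathbf f\in\Sord$ and $\qfr\nmid p\nfr$, and let $C(\qfr)\in\Lambda$ be the eigenvalue of $T(\qfr)$ on $\bth$. For classical $f$ of level $\nfr$, the form $(T(\qfr)-C(\qfr)(\rho))f$ is orthogonal to $\theta_{\psi\rho}$. By (H2) and \eqref{eq:interp}, the value of $\bla(T(\qfr)\mathbf f-C(\qfr)\mathbf f)$ at $\rho$ is therefore divisible by $p^{\min w}$. Passing to the limit as in Lemma \ref{compare}, we find that it vanishes identically. Thus $\bla$ is a Hecke eigenfunctional with the eigenvalues of $\bth$. As $\Lc\neq0$, its kernel is $\mathbf S^\perp$.

It remains to prove surjectivity. Let $P=(\rho,\rho')\in\LL^-\times\LL$, and let $m(P)$ be the minimum of $l$ and of the entries of $w'$ and $j$. This function is as in Lemma \ref{compare}, and $\min w\geq m(P)$ when $m(P)\geq0$.

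Let $m(P)$ be large. Modulo $p^{m(P)}$, we may discard from $\theta'$ the terms in which $x$ is not a unit at all $\Pfr$, and from $\mathrm d^jE$ the terms whose exponent is not prime to $p$. The remaining coefficients of $\mathrm d^jE$ are finite integral combinations of the functions $\xi^jr^{l-1}\omega(\afr)^{-1}$, with $\xi$ and $r$ prime to $p$. They are the coefficients of Katz's Eisenstein measure. We obtain a tuple $\mathbf G'$ of $q$-series over $W[[Z^-\times Z]]$ with
$$\mathbf G'_{P,\cfr}\equiv\Nm\cfr^n\,\theta'_\cfr\,\mathrm d^jE_\cfr\pmod{p^{m(P)}}.$$
By passing to the limit, its specialization at every lattice point is a $p$-adic cusp form whose weight depends only on $\rho$. By (V1) and density, $\mathbf G'$ has components in $\Vc\hat\otimes W[[Z^-\times Z]]$. Taking the trace to level $\nfr$ and applying $e$ gives an element $\mathbf G\in\Sord\hat\otimes W[[Z]]$. Put
$$A:=\bla(\mathbf G)\in W[[Z^-\times Z]].$$

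We compute $A(P)$ as in \cite{Hi91}. Since $w+1>2j$, we can write $G=\sum_{0\leq i\leq j}\delta^ih_i$ with holomorphic cusp forms $h_i$. Comparing the terms free of $v^{-1}$ gives the same identity with $\mathrm d$ in place of $\delta$. For $i\neq0$, the projector $e$ kills $\mathrm d^ih_i$, and $\delta^ih_i$ is orthogonal to all holomorphic forms. Let $h$ be the trace of $h_0$ to level $\nfr$. Then
$$\mathbf G_P\equiv eh\pmod{p^{m(P)}},\qquad\langle h,\theta_{\psi\rho}\rangle=\langle G,\theta_{\psi\rho}\rangle.$$
Also $e\theta_{\psi\rho}=u'_\rho\bth_\rho$, with $u'_\rho\equiv1\pmod{p^{\min w}}$. Since $\bla_\rho$ is a Hecke eigenfunctional on nearly ordinary forms,
$$A(P)\equiv\bla_\rho(eh)=u'_\rho\,\Lc(\rho)\,\frac{\langle G,\theta_{\psi\rho}\rangle}{\langle\theta_{\psi\rho},\theta_{\psi\rho}\rangle}\pmod{p^{m(P)}}.$$
By \eqref{eq:L}, \eqref{eq:RS1} and Theorem \ref{katz}, Lemma \ref{compare} now shows that $A$ is a unit multiple of
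$$(\rho,\rho')\mapsto L_p(\psi^*\rho\rho')\,L_p(\psi^*\rho\rho'^c).$$

Set $\rho=1$. By Theorem \ref{katz}, both factors are non-zero in the domain $\Fp[[Z]]$. Hence, if $A$ is expanded as a power series in the variables of $Z$, one of its coefficients is a unit of $\Lambda$. The corresponding coefficient $\mathbf f\in\Sord$ of $\mathbf G$ satisfies $\bla(\mathbf f)\in\Lambda^\times$. This proves surjectivity, and $\bla$ induces the stated isomorphism.

Finally, by (H1), each $\bla_\rho$ is a surjective Hecke eigenfunctional on the integral nearly ordinary forms at $\rho$. It sends $\bth_\rho$ to $\Lc(\rho)$, which gives the last assertion.
\end{proof}

\begin{corollary}\label{period}
Suppose that $\theta_\psi$ has weight $w+1$ with $w\geq4$. Then $\langle f,\theta_\psi\rangle/\Omega^{2w}$ is $p$-integral for every integral cusp form $f$ with the weight, level and central character of $\theta_\psi$, and is a $p$-adic unit for some such $f$.
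\end{corollary}

\begin{proof}
Integrality is \eqref{eq:interp} at $\rho=1$. By Theorem \ref{main}, $\bla_1$ takes a unit value on some integral nearly ordinary form. By (H2), this form is congruent modulo $p$ to an integral classical form $f$ of level $\nfr$. Then $\bla_1(f)$ is a unit, and \eqref{eq:interp} gives the result.
\end{proof}

\begin{thebibliography}{ELS22}

\bibitem[BD21]{BD21} A.~Betina and M.~Dimitrov, \emph{Geometry of the eigencurve at CM points and trivial zeros of Katz $p$-adic $L$-functions}, Adv. Math. \textbf{384} (2021); arXiv:1907.09422.

\bibitem[BH13]{BH13} A.~Burungale and M.-L.~Hsieh, \emph{The vanishing of $\mu$-invariant of $p$-adic Hecke $L$-functions for CM fields}, Int. Math. Res. Not. (2013), 1014--1027.

\bibitem[Ch90]{Ch90} C.-L.~Chai, \emph{Arithmetic minimal compactification of the Hilbert--Blumenthal moduli spaces}, Ann. of Math. \textbf{131} (1990), 541--554.

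\bibitem[Ch95]{Ch95} C.-L.~Chai, \emph{Every ordinary symplectic isogeny class in positive characteristic is dense in the moduli}, Invent. Math. \textbf{121} (1995), 439--479.

\bibitem[ELS22]{ELS} S.~Ehlen, Y.~Li and M.~Schwagenscheidt, \emph{Harmonic Maass forms associated with CM newforms}, arXiv:2210.07341.

\bibitem[GS26]{GS26} G.~Gamarra Segovia, \emph{Eisenstein-Kronecker classes on Hilbert moduli spaces and a new construction of Katz's $p$-adic measure}, arXiv:2606.10626.

\bibitem[Hi91]{Hi91} H.~Hida, \emph{On $p$-adic $L$-functions of $GL(2)\times GL(2)$ over totally real fields}, Ann. Inst. Fourier \textbf{41} (1991), 311--391.

\bibitem[Hi02]{Hi02} H.~Hida, \emph{Control theorems of coherent sheaves on Shimura varieties of PEL type}, J. Inst. Math. Jussieu \textbf{1} (2002), 1--76.

\bibitem[Hi04]{Hi04} H.~Hida, \emph{$p$-adic automorphic forms on Shimura varieties}, Springer, 2004.

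\bibitem[Hi06]{Hi06} H.~Hida, \emph{Anticyclotomic main conjectures}, Doc. Math., Extra Volume Coates (2006), 465--532.

\bibitem[Hi07]{Hi07} H.~Hida, \emph{Non-vanishing modulo $p$ of Hecke $L$-values and application}, in: $L$-functions and Galois representations, Cambridge Univ. Press, 2007, 207--269.

\bibitem[Hi09]{Hi09} H.~Hida, \emph{Quadratic exercises in Iwasawa theory}, Int. Math. Res. Not. (2009), 912--952.

\bibitem[HT93]{HT93} H.~Hida and J.~Tilouine, \emph{Anti-cyclotomic Katz $p$-adic $L$-functions and congruence modules}, Ann. Sci. \'Ecole Norm. Sup. \textbf{26} (1993), 189--259.

\bibitem[Ka78]{Ka78} N.~Katz, \emph{$p$-adic $L$-functions for CM fields}, Invent. Math. \textbf{49} (1978), 199--297.

\bibitem[KS25]{KS25} G.~Kings and J.~Sprang, \emph{Eisenstein--Kronecker classes, integrality of critical values of Hecke $L$-functions and $p$-adic interpolation}, Ann. of Math. \textbf{202} (2025).

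\bibitem[Sh72]{Sh72} H.~Shimizu, \emph{Theta series and automorphic forms on $GL_2$}, J. Math. Soc. Japan \textbf{24} (1972), 638--683.

\bibitem[Sh78]{Sh78} G.~Shimura, \emph{The special values of the zeta functions associated with Hilbert modular forms}, Duke Math. J. \textbf{45} (1978), 637--679.

\bibitem[Vi19]{Vi19} M.~Viazovska, \emph{Petersson inner products of weight-one modular forms}, J. Reine Angew. Math. \textbf{749} (2019), 133--159.

\end{thebibliography}

\end{document}
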